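\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[a4paper,margin=2.8truecm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Pivot measures and lipid bilayers]{Pivot measures on interfaces and the bending energy of lipid bilayers}
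\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Peletier--R\"oger energy for lipid bilayers, which adds to the perimeter of a set the cost of transporting this set into its complement. Lussardi, Peletier and R\"oger conjectured that in $\R^3$, as the thickness vanishes, configurations of bounded energy concentrate on a generalized surface whose Helfrich energy bounds their energy from below. We prove this in every dimension and for every cost $|x-y|^p$, $p\ge1$. The limit is an integral curvature varifold of even multiplicity, and $\Gamma$-convergence holds at every smooth closed hypersurface. The proof treats the point where the mass leaves the set as an intermediate stop (a pivot), which turns the energy into an integral over the interface. As an application, we show that minimizers of large volume in $\R^3$ are asymptotically round vesicles, and we compute their energy up to a vanishing error.
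\end{abstract}

\maketitle

\section{Introduction}

We study a variational model in which a set $E\subset\R^d$ pays for its perimeter and for the transport of its volume to its own exterior. Throughout, $d\ge2$, $n:=d-1$ and $p\ge1$. A pair $(E,g)$ is \emph{admissible} if $E$ has finite volume and finite perimeter and the density $g$ satisfies
\[0\le g\le1-\one_E,\qquad\int g\d x=|E|.\]
Writing $W_p^p(\one_E,g)$ for the least value of $\int|x-y|^p\d\gamma$ among plans $\gamma$ with marginals $\one_E$ and $g$, we set, for $\eps>0$,
\begin{equation}\label{energy}
\cG_{\eps,p}(E,g):=\frac1{\eps^2}\Big(\Per(E)+\frac{W_p^p(\one_E,g)}{p\,\eps^{p+1}}-\frac{p+1}{p}\,\frac{|E|}{\eps}\Big).
\end{equation}
For $p=1$ and $g=\one_F$ this is the energy introduced by Peletier and R\"oger \cite{PR} for lipid bilayers. The tails of the lipids fill $E$ and their heads fill $F$; the perimeter accounts for the hydrophobic effect, and the transport term for the bond between heads and tails. The volume term is chosen so that a flat slab of thickness $2\eps$ has zero energy. No surface is built into the model, and one asks whether bounds on the energy and on the mass $|E|/\eps$ produce, as $\eps\to0$, the two basic features of a membrane:
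\begin{itemize}
\item concentration of $\eps^{-1}\one_E$ on a hypersurface without boundary, covered by an even number of layers;
\item resistance to bending, measured by a quadratic function of the curvatures as in Helfrich's theory \cite{Hel}.
\end{itemize}

For $d=2$ and $p=1$ a positive answer is given in \cite{PR}, the limit being the elastica functional. In the physical case $d=3$, $p=1$, Lussardi, Peletier and R\"oger \cite{LPR} proved a lower estimate at fixed $\eps$ and built bilayers around smooth surfaces. They conjectured that all limits are generalized surfaces with square integrable curvature, and that the energy is asymptotically at least the integral of $\frac14H^2-\frac16K$, where $H$ and $K$ are the sum and the product of the principal curvatures. Their estimate does not pass to the limit directly, since it sees only the approximate derivative of the direction of transport and degenerates on rays carrying little mass. Lussardi and R\"oger \cite{LR} then treated a simplified energy, in which a regular director field on the whole interface is part of the data, and Merlet \cite{Mer} derived a bending energy from a different model. To our knowledge the conjecture itself has remained open, and no such limit is known for $p>1$.

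Our first aim is to prove the conjecture, for all $d$ and $p$ and with no assumption on the regularity, topology or confinement of the sets. We show in Theorem \ref{main} that every limit is an integral varifold of even multiplicity with a second fundamental form $A$ in $L^2$, and that the energy is asymptotically at least the integral of
\begin{equation}\label{defQ}
Q_p(A):=\frac{p+3}{24}(\tr A)^2+\frac1{12}|A|^2,
\end{equation}
where $|A|$ is the Frobenius norm. For $d=3$ this is $\frac{p+5}{24}H^2-\frac16K$. The bound is attained at every smooth closed hypersurface.

\smallskip

Our second aim concerns the minimization of $\Per(E)+\frac1pW_p^p(\one_E,g)$ at fixed volume $m$. Problems of this kind were studied by Buttazzo, Carlier and Laborde \cite{BCL}. Existence of minimizers in the whole space was obtained in \cite{XZ,NTV,CTG}, and Candau-Tilh and Goldman \cite{CTG} showed that they are balls when $m$ is small. We treat the opposite regime in $\R^3$. By Theorem \ref{vesicle}, the minimal value is $\frac{p+1}pm+\frac{4\pi}3(p+4)+o(1)$ as $m\to\infty$, and rescaled minimizers concentrate on a round sphere.

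\smallskip

The method comes from the work of Buttazzo, Carlier and Eichinger \cite{BCE} on transport through a constrained intermediate stop. When the stop lies on a hypersurface, they use its optimality to write an endpoint as a Lipschitz function of the stop and of one scalar parameter, and deduce that the law of the stop, the \emph{pivot measure}, has a density. For strictly convex costs they also bound the interior density of the pivot through a Jacobian equation. We combine these two arguments, taking as pivot the point where a particle leaves $E$ and as parameter the time at which it does so. This replaces the transport rays of \cite{PR,LPR} and gives an exact formula for \eqref{energy}. The Lipschitz bound then lets us extend the direction of transport across the degenerate part of the interface at a controlled cost.

\smallskip

Section \ref{sec:model} contains an explicit construction, the statement of the main result and a reduction to smooth sets. The pivot is analyzed in Section \ref{sec:pivot}. We pass to the limit in Section \ref{sec:limit}, and Section \ref{sec:vesicle} is devoted to minimizers of large volume.

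\section{The bilayer energy and its limit}\label{sec:model}

For a unit vector $\xi$ we set $P_\xi:=\id-\xi\otimes\xi$. On a hypersurface $\Gamma$ we write $\nabla_\Gamma$, $\dive_\Gamma$ and $D_\Gamma$ for tangential derivatives; $D_\Gamma X$ is viewed as a $d\times d$ matrix which vanishes on the normal. Weak* convergence of measures is tested against $C_c(\R^d)$, and narrow convergence against $C_b(\R^d)$.

\subsection{Explicit bilayers around a smooth hypersurface}

We call \emph{smooth membrane} a measure $\mu=\vartheta\cH^n\res\Gamma$, where $\Gamma$ is a smooth compact embedded hypersurface without boundary and $\vartheta:\Gamma\to\{2,4,\dots\}$ is locally constant. We choose a unit normal $\nu$ and set $A:=D_\Gamma\nu$, $H:=\tr A$. The following construction is adapted from \cite{PR,LPR} and shows where \eqref{defQ} comes from.

\begin{proposition}\label{recovery}
Let $\mu$ be a smooth membrane. For small $\eps$ there are admissible pairs $(E_\eps,\one_{F_\eps})$ such that $|E_\eps|=\eps\mu(\R^d)$, $\eps^{-1}\one_{E_\eps}\to\mu$ narrowly, and
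\[\limsup_{\eps\to0}\cG_{\eps,p}(E_\eps,\one_{F_\eps})\le\int Q_p(A)\d\mu.\]
\end{proposition}

\begin{proof}
Suppose first that $\vartheta=2$. For $x\in\Gamma$ let $w(x,t):=\det(\id+tA(x))$, and define $t(x,m)$ for small $m$ by $\int_0^{t(x,m)}w(x,s)\d s=m$. In the coordinates $(x,m)\mapsto x+t(x,m)\nu(x)$ the volume element is $\d\cH^n\d m$. Denoting derivatives in $m$ by primes, we have
\[t'=1/w,\qquad t''(x,0)=-H,\qquad t'''(x,0)=2H^2+|A|^2.\]
Put $m_\pm:=\eps(1\pm\eps H)$ and
\[E_\eps:=\{-m_-<m<m_+\},\qquad F_\eps:=\{-2m_-<m<2m_+\}\setminus E_\eps.\]
The volumes and the convergence are as required. We transport $E_\eps$ onto $F_\eps$ by adding $m_+$ to $m$ when $m>0$ and subtracting $m_-$ when $m<0$. Changing $\nu$ into $-\nu$ exchanges the two halves, so we only compute the contribution of $\{m>0\}$.

Since $t(\cdot,m_+)=\eps+O(\eps^2)$ in $C^1(\Gamma)$, the area element of the face $\{m=m_+\}$ is $w_++O(\eps^4)$, where $w_+:=w(x,t(x,m_+))=1+\eps H+O(\eps^2)$. The distance travelled, divided by $\eps$, is
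\[\ell:=\eps^{-1}\big(t(x,m+m_+)-t(x,m)\big)=1+H(\eps/2-m)+O(\eps^2).\]
A Taylor expansion of $t$ at $m_+$ gives the first of the two formulas
\begin{align*}
\frac1\eps\int_0^{m_+}\ell\d m&=\frac{m_+^2}{\eps^2w_+}+\frac{\eps^2}{12}(2H^2+|A|^2)+O(\eps^3),\\
\frac1\eps\int_0^{m_+}(\ell-1)^2\d m&=\frac{\eps^2}{12}H^2+O(\eps^3).
\end{align*}
Moreover $\frac1p\ell^p-\frac{p+1}p=\ell-2+\frac{p-1}2(\ell-1)^2+O(\eps^3)$. Per unit area of $\Gamma$, this half thus contributes
\[\frac{(w_+-m_+/\eps)^2}{w_+}+\eps^2Q_p(A)+O(\eps^3)=\eps^2Q_p(A)+O(\eps^3)\]
to the bracket in \eqref{energy}, which settles the case $\vartheta=2$. In general, we replace each component of multiplicity $2k$ by $k$ nearby parallel copies, dilate slightly to restore the total mass, and use a diagonal argument.
\end{proof}

\subsection{General membranes, main result, reduction to smooth sets}

We call \emph{membrane} a finite measure $\mu=\vartheta\cH^n\res\Gamma$ with the following properties. The set $\Gamma$ is countably $n$-rectifiable, with a measurable unit normal $\nu$, and $\vartheta$ takes values in $\{2,4,\dots\}$. Moreover, there is a field of symmetric matrices $A\in L^2(\mu)$ such that $A\nu=0$ and
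\begin{equation}\label{curv}
\int\big[P_\nu\nabla_x\varphi(x,\nu)+A\nabla_\xi\varphi(x,\nu)-\varphi(x,\nu)(\tr A)\nu\big]\d\mu=0
\end{equation}
for every $\varphi(x,\xi)$ in $C_c^1(\R^d\times\R^d)$ which is even in $\xi$. This says that $\mu$ is the weight of a curvature varifold in the sense of Hutchinson \cite{Hut}, with even multiplicity.

Given $\nu$, the field $A$ is unique. Indeed, if $B$ is the difference of two such fields, test functions equal to $\zeta(x)$ and to $\zeta(x)(u\cdot\xi)^2$ near $\{|\xi|=1\}$ give first $\tr B=0$ and then $(u\cdot\nu)Bu=0$ a.e., for all $u\in\mathbb Q^d$; hence $B=0$. Reversing $\nu$ changes the sign of $A$, so that $Q_p(A)$ depends only on $\mu$. For a smooth membrane, \eqref{curv} is the tangential divergence theorem and $A=D_\Gamma\nu$.

\begin{theorem}\label{main}
Let $\eps_j\to0$ and let $(E_j,g_j)$ be admissible pairs with
\[\sup_j\Big(\frac{|E_j|}{\eps_j}+\cG_{\eps_j,p}(E_j,g_j)\Big)<+\infty.\]
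Assume that $\eps_j^{-1}\one_{E_j}\to\mu$ weakly*, which always holds along a subsequence. Then $\eps_j^{-1}g_j\to\mu$ weakly*, the measure $\mu$ is a membrane, and
\[\int Q_p(A)\d\mu\le\liminf_{j\to\infty}\cG_{\eps_j,p}(E_j,g_j).\]
\end{theorem}

The proof occupies Sections \ref{sec:pivot} and \ref{sec:limit}. With Proposition \ref{recovery} it gives:

\begin{corollary}
As functionals of $(\eps^{-1}\one_E,\eps^{-1}g)$, with the weak* or the narrow convergence, the energies $\cG_{\eps,p}$ $\Gamma$-converge to $\int Q_p(A)\d\mu$ at $(\mu,\mu)$ for every smooth membrane $\mu$. This remains true if one imposes $|E|=\eps\mu(\R^d)$ and requires $g$ to be an indicator function.
\end{corollary}

\begin{remark}
We do not characterize the singular membranes which admit a recovery sequence. Some restriction is needed, since already for $d=2$ and $p=1$ the limit curves cannot cross transversally \cite{PR}.
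\end{remark}

An admissible pair is \emph{regular} if $E$ is a smooth bounded open set and $g$ has compact support. The next lemma reduces the problem to regular pairs and strictly convex costs.

\begin{lemma}\label{smoothing}
Let $(E,g)$ be admissible with finite energy and let $\eta>0$. There are a regular pair $(E',g')$ and an exponent $q\in(p,p+1)$ such that $|E\triangle E'|\le\eta$ and $\cG_{\eps,q}(E',g')\le\cG_{\eps,p}(E,g)+\eta$.
\end{lemma}

\begin{proof}
Take smooth bounded open sets $E_k$ with $|E_k\triangle E|\to0$ and $\Per(E_k)\to\Per(E)$, see Chapter 13 of \cite{Mag}. Restrict an optimal plan between $\one_E$ and $g$ to $E_k\times(B_k\setminus E_k)$, where $B_k$ is the ball of radius $k$, and call $f_k$, $g_k$ the marginals of the restriction. The discarded mass is at most $|E_k\triangle E|+\int_{\R^d\setminus B_k}g$, so $r_k:=\one_{E_k}-f_k\ge0$ tends to $0$ in $L^1$.

Let $s_k:=1-\one_{E_k}-g_k\ge0$ and fix $R$ with $|B_R|\ge1+2\sup_k|E_k|$, so that $\int_{B_R(x)}s_k\ge1$ for all $x$. We complete the plan by spreading the mass $r_k(x)\d x$ over $B_R(x)$ proportionally to $s_k$. This costs at most $R^p\int r_k$, and adds to $g_k$ a compactly supported density bounded by $s_k\int r_k$. For large $k$ the resulting pair is therefore regular, and the energy computed with this plan is at most $\cG_{\eps,p}(E,g)+\eta/2$. Finally, the cost of a compactly supported plan is continuous in the exponent.
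\end{proof}

\section{The pivot on the interface}\label{sec:pivot}

In this section $(E,g)$ is a regular pair and $q\in(p,p+1)$. We write $\Sigma:=\partial E$, $\nu$ for the outer normal, $\sigma:=\cH^n\res\Sigma$ and $c(v):=|v|^q/q$. Given $\delta\in(0,1/4)$, the letter $C$ denotes constants which depend only on $d$, $p$ and $\delta$. They must not depend on $q$, because $q$ is arbitrarily close to $1$ when $p=1$. We take $\eps=1$ until Proposition \ref{director}.

\subsection{Lipschitz parametrization and an energy identity}

We recall the structure of the optimal map, following \cite{GM}. By duality, there is a continuous function $\psi_1$ on $\spt g$ such that optimal plans are concentrated on the pairs $(x,y)$ for which $y$ achieves
\[\psi(x):=\max_{y\in\spt g}\{\psi_1(y)-c(y-x)\}.\]
Since $E$ does not meet $\spt g$, the function $\psi$ is locally semiconvex in $E$. Where it is differentiable, the maximizer is $y=x+v(x)$, with $\nabla c(v)=\nabla\psi(x)$ and $v\ne0$. Any two such pairs satisfy
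\begin{equation}\label{mono}
c(y-x)+c(y'-x')\le c(y'-x)+c(y-x').
\end{equation}
By Alexandrov's theorem $v$ is differentiable a.e., relative to its domain, with derivative $B=D^2c(v)^{-1}D^2\psi$. This matrix is self-adjoint for the scalar product $D^2c(v)$. Its eigenvalues are at least $-1$, because $\psi+c(y-\cdot)$ is minimal at $x$. The set of differentiability is a countable union of Borel sets on which $v$ is Lipschitz. For a Borel subset $Z$ of one of them, the bound $g\le1$ and the area formula give $|Z|\le|(\id+v)(Z)|\le\int_Z\det(\id+B)$. Hence
\begin{equation}\label{jac}
\det(\id+B)\ge1\qquad\text{a.e. in }E.
\end{equation}

Let $E_0\subset E$ be a Borel set of full measure on which all this holds and $x+v(x)\notin\overline E$. For $x\in E_0$ we write $v=\ell\theta$, with $\ell>0$ and $|\theta|=1$, and define the exit time and the \emph{pivot} by
\[\tau:=\min\{t>0:\ x+tv\in\Sigma\}\in(0,1),\qquad z:=x+\tau v.\]
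The first estimate below is a form of Mather's shortening lemma (see Chapter 8 of \cite{Vil}). We prove it in order to check that it is uniform in $q$.

\begin{lemma}\label{cross}
Let $x,x'\in E_0$ satisfy $\tau,\tau'\in[\delta,1-\delta]$ and $\ell,\ell'\in[\delta,1/\delta]$. Then
\begin{equation}\label{lipdir}
|\nabla c(v)-\nabla c(v')|+|\theta-\theta'|\le C\big(|z-z'|+|\tau-\tau'|\big).
\end{equation}
If in addition $z=z'$, then $|\ell-\ell'|\le C|\tau-\tau'|$.
\end{lemma}

\begin{proof}
Split the cost at time $\tau$ into
\[c_0(x,\zeta):=\tau\,c\Big(\frac{\zeta-x}\tau\Big),\qquad c_1(\zeta,y):=(1-\tau)\,c\Big(\frac{y-\zeta}{1-\tau}\Big).\]
By convexity $c(y-x)\le c_0(x,\zeta)+c_1(\zeta,y)$, with equality for $\zeta=(1-\tau)x+\tau y$. Set $w:=x'+\tau v'$ and $r:=|w-z|\le|z-z'|+|\tau-\tau'|/\delta$. From \eqref{mono} we get, for all $u\in\R^d$,
\[c_0(x,z)+c_0(x',w)+c_1(w,y')\le c_0(x,z+u)+c_1(z+u,y')+c_0(x',z),\]
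the term $c_1(z,y)$ having cancelled. If $|u|,r<\delta^2/4$, the arguments of $c$ stay within $\delta/2$ of $v$ or $v'$, where $|D^2c|\le C$. Taylor's formula then gives
\[0\le\big(\nabla c(v)-\nabla c(v')\big)\cdot u+C(|u|^2+r^2).\]
Choosing the direction of $u$ suitably and letting $|u|\downarrow r$, we obtain $|\nabla c(v)-\nabla c(v')|\le Cr$. For $r\ge\delta^2/4$ this bound is obvious. As $\nabla c(v)=\ell^{q-1}\theta$ and $\ell^{q-1}\ge\delta^p$, \eqref{lipdir} follows.

Now let $z=z'$ and put $\alpha:=\tau\ell$, $\beta:=(1-\tau)\ell$, and likewise $\alpha'$, $\beta'$. By \eqref{mono} and the triangle inequality,
\[(\alpha+\beta)^q+(\alpha'+\beta')^q\le(\alpha+\beta')^q+(\alpha'+\beta)^q.\]
Since $q>1$, this forces $(\alpha'-\alpha)(\beta'-\beta)\le0$. On the other hand
\[\alpha'-\alpha=\tau(\ell'-\ell)+(\tau'-\tau)\ell',\qquad\beta'-\beta=(1-\tau)(\ell'-\ell)-(\tau'-\tau)\ell',\]
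and these would have the same strict sign if $\delta|\ell'-\ell|>\ell'|\tau'-\tau|$.
\end{proof}

Since $\delta$ is arbitrary, the Borel map $x\mapsto(z,\tau)$ is injective on $E_0$. Its image $S\subset\Sigma\times(0,1)$ is thus a Borel set, and we may regard $x$, $v$, $\ell$, $\theta$ and $B$ as functions on $S$. We also define on $S$
\[a:=\theta\cdot\nu(z),\qquad M:=B(\id+\tau B)^{-1},\qquad\rho:=\det(\id-\tau M)=\frac1{\det(\id+\tau B)}.\]
Note that $0\le a\le1$, since the particle reaches $z$ from inside $E$. Finally we set
\begin{equation}\label{defk}
k(\ell):=1-\ell+\ell\,\frac{\ell^q-1}q\ge(\ell-1)^2.
\end{equation}

\begin{proposition}\label{identity}
At a.e. point of $S$, the approximate differential of $v$ is
\begin{equation}\label{dv}
\mathrm dv=M(\mathrm dz-v\d\tau).
\end{equation}
For every bounded Borel function $\zeta$,
\begin{equation}\label{area}
\int_E\zeta\d x=\int_S\zeta(z-\tau v)\,a\rho\ell\d\sigma\d\tau.
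\end{equation}
Consequently
\begin{equation}\label{exact}
\cG_{1,q}(E,g)=\int_{\Sigma\times(0,1)}e\d\sigma\d\tau,\qquad
e:=\begin{cases}1-a\rho+a\rho\,k(\ell)&\text{on }S,\\1&\text{elsewhere.}\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
Let $S_\delta$ be the part of $S$ where $\tau\in[\delta,1-\delta]$ and $\ell\in[\delta,1/\delta]$. By \eqref{lipdir}, the maps $v$ and $x=z-\tau v$ are Lipschitz on $S_\delta$, with a constant which may depend on $q$. Differentiating $x+\tau v(x)=z$ at a.e. point of $S_\delta$ gives
\[(\id+\tau B)\d x=\mathrm dz-v\d\tau.\]
This proves \eqref{dv} and shows that the Jacobian of the injective map $(z,\tau)\mapsto x$ is $\rho\,|v\cdot\nu|=a\rho\ell$. The area formula on $S_\delta$, with $\delta\downarrow0$, yields \eqref{area}. To get \eqref{exact}, take $\zeta=(|v|^q-q-1)/q$ and add $\Per(E)=\int_{\Sigma\times(0,1)}\d\sigma\d\tau$.
\end{proof}

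In particular the pivot measure, that is the image of $\one_E$ under $x\mapsto z$, has density $\int\one_Sa\rho\ell\d\tau$ with respect to $\sigma$. We next show that $e$ controls the quantities
\[M_0:=P_\theta MP_\theta,\qquad b:=\theta\cdot M\theta.\]

\begin{lemma}\label{pointwise}
The function $e$ is nonnegative, $\rho\le1$, and $M_0$ is symmetric. There is $e_0\in(0,1/8)$, depending only on $d$, $p$ and $\delta$, such that the set
\[G:=\{(z,\tau)\in\Sigma\times[\delta,1-\delta]:\ e\le e_0\}\]
is contained in $S\cap\{1/2\le\ell\le3/2\}$, and such that on $G$
\begin{gather}
|\theta-\nu|^2+(\ell-1)^2+|P_\theta M|^2+b^2+|b+\tr M_0|\le Ce,\label{rough}\\
(1-2\delta)\Big[\frac{\tau(1-\tau)}2\big(|M_0|^2+b^2\big)+\frac{p+1}2(\ell-1)^2\Big]\le e.\label{sharp}
\end{gather}
\end{lemma}

\begin{proof}
Like $B$, the matrix $M$ is self-adjoint for $D^2c(v)=\ell^{q-2}(P_\theta+(q-1)\theta\otimes\theta)$. Thus its eigenvalues $\lambda_i$ are real, $M_0$ is symmetric, and $u\cdot M\theta=(q-1)\,\theta\cdot Mu$ for $u\perp\theta$. It follows that
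\begin{equation}\label{trace}
s^2:=\sum_i\lambda_i^2=\tr(M^2)=|M_0|^2+b^2+\frac2{q-1}|P_\theta M\theta|^2,
\end{equation}
where $s\ge0$. In particular $|P_\theta M|^2+b^2\le Cs^2$, because $q-1<p$.

We now quantify McCann's concavity of the Jacobian \cite{McC}. We have $\id-\tau M=(\id+\tau B)^{-1}$ and $\id+(1-\tau)M=(\id+B)(\id+\tau B)^{-1}$. By \eqref{jac} both matrices have positive eigenvalues, and the determinant of the second one is at least $\rho$. Hence $-\log\rho\ge\sum_ih(\lambda_i)$, where
\[h(\lambda):=-(1-\tau)\log(1-\tau\lambda)-\tau\log(1+(1-\tau)\lambda).\]
Since $h(0)=h'(0)=0$ and $h''(\lambda)\ge\tau(1-\tau)(1+|\lambda|)^{-2}$, we get
\begin{equation}\label{logrho}
-\log\rho\ge\frac{\tau(1-\tau)}2\,\frac{s^2}{(1+s)^2}.
\end{equation}
So $\rho\le1$ and $e\ge0$.

Clearly $G\subset S$. On $G$ the numbers $a$, $\rho$ and $a\rho$ are at least $1-e$, whence $|\theta-\nu|^2\le2e$ and, by \eqref{defk}, $(\ell-1)^2\le2e\le1/4$. For small $e_0$, \eqref{logrho} gives $s^2\le Ce\le1/4$. The expansion $\log\rho=-\tau\tr M+O(s^2)$ then gives $|\tr M|\le Ce$, and \eqref{rough} is proved. Finally,
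\[e\ge1-\rho+(1-e)k(\ell)\ge(1-e)\big(-\log\rho+k(\ell)\big).\]
As $k(1)=k'(1)=0$ and $k''=(q+1)\ell^{q-1}$, we have $k(\ell)\ge\frac{p+1}2(1-\sqrt{2e})^p(\ell-1)^2$. Together with \eqref{trace} and \eqref{logrho}, this gives \eqref{sharp} for $e_0$ small enough.
\end{proof}

By Lemma \ref{smoothing} and scaling, it follows that $\cG_{\eps,p}\ge0$ on all admissible pairs.

\subsection{Construction of a director field}

Outside $G$ we know nothing about the transport, but $e$ is bounded from below there. Any uniformly Lipschitz extension of $\theta$ is therefore controlled by the energy.

\begin{proposition}\label{director}
Let $\eps\in(0,1]$ and $\cE:=\cG_{\eps,q}(E,g)$. There are a map $\Theta:\R^d\to\R^d$ with $|\Theta|\le1$ and $\Lip\Theta\le C/\eps$, a field of symmetric matrices $A$ on $\Sigma$ and a function $H$ on $\Sigma$ such that
\begin{gather}
\int\big(\eps^{-2}|\Theta-\nu|^2+|D_\Sigma\Theta|^2\big)\d\sigma\le C\cE,\label{d1}\\
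\int\big(|D_\Sigma\Theta-A|+|H-\tr A|\big)\d\sigma\le C\eps\cE,\label{d2}\\
(1-2\delta)^4\int\Big(\frac{p+3}{24}H^2+\frac1{12}|A|^2\Big)\d\sigma\le\cE.\label{d3}
\end{gather}
Moreover, if $|\zeta|\le1$ and $\Lip\zeta\le1$, then
\begin{equation}\label{d4}
\Big|\frac1\eps\int_E\zeta\d x-\int\zeta\d\sigma\Big|\le C\eps\big(\cE+\sigma(\Sigma)\big).
\end{equation}
\end{proposition}

\begin{proof}
We have the scaling relation
\begin{equation}\label{scaling}
\cG_{\eps,q}(E,g)=\eps^{n-2}\,\cG_{1,q}\big(E/\eps,g(\eps\,\cdot)\big).
\end{equation}
It is thus enough to construct $\Theta$, $A$, $H$ for $\eps=1$, and to take $\Theta(\cdot/\eps)$, $\eps^{-1}A(\cdot/\eps)$, $\eps^{-1}H(\cdot/\eps)$ in general.

By \eqref{lipdir}, the restriction of $\theta$ to $G$ has a $C$-Lipschitz extension $\tilde\theta$ to $\R^d\times\R$ with $|\tilde\theta|\le1$. By \eqref{dv}, its tangential derivative in $z$ is $D_\Sigma\tilde\theta=\ell^{-1}P_\theta MP_\nu$ a.e. on $G$, and this differs from $M_0$ by at most $C|P_\theta M|(|\ell-1|+|\theta-\nu|)$. Using \eqref{rough} on $G$ and $e>e_0$ outside $G$, we get
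\begin{equation}\label{ext}
|\tilde\theta-\nu|^2+|D_\Sigma\tilde\theta|^2+|D_\Sigma\tilde\theta-\one_GM_0|\le Ce\qquad\text{a.e. on }\Sigma\times[\delta,1-\delta].
\end{equation}

We average in $\tau$ with the probability density
\[\omega(\tau):=\frac{6(\tau-\delta)(1-\delta-\tau)}{(1-2\delta)^3}\qquad\text{on }[\delta,1-\delta].\]
It vanishes at the endpoints and satisfies
\begin{equation}\label{omega}
\omega\le\frac{6\tau(1-\tau)}{(1-2\delta)^3},\qquad\int_\delta^{1-\delta}|\omega'|^2\d\tau=\frac{12}{(1-2\delta)^3}.
\end{equation}
Let $G_z:=\{\tau:(z,\tau)\in G\}$ and $\bar e(z):=\int_0^1e(z,\tau)\d\tau$, and define
\begin{align*}
\Theta&:=\int_\delta^{1-\delta}\tilde\theta\,\omega\d\tau,&A&:=\int_{G_z}M_0\,\omega\d\tau,\\
H_1&:=-\int_{G_z}b\,\omega\d\tau,&H_2&:=-\int_{G_z}(\ell-1)\,\omega'\d\tau.
\end{align*}
By \eqref{ext} and \eqref{rough}, a.e. on $\Sigma$,
\[|\Theta-\nu|^2+|D_\Sigma\Theta|^2+|D_\Sigma\Theta-A|+|H_1-\tr A|\le C\bar e.\]

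To compare $H_2$ with $H_1$, fix $z$. By the second part of Lemma \ref{cross}, $\ell(z,\cdot)$ extends from $G_z$ to a $C$-Lipschitz function $\tilde\ell:[\delta,1-\delta]\to[1/2,3/2]$. For a.e. $z$, \eqref{dv} gives $\tilde\ell'=-\ell b$ a.e. on $G_z$. In the identity
\[\int_\delta^{1-\delta}(\tilde\ell-1)\,\omega'\d\tau=-\int_\delta^{1-\delta}\tilde\ell'\,\omega\d\tau,\]
the complement of $G_z$, whose length is at most $\bar e/e_0$, contributes at most $C\bar e$ to each side. Since $|(\ell-1)b|\le Ce$ on $G$, we conclude that $|H_2-H_1|\le C\bar e$. Thus \eqref{d1} and \eqref{d2} follow from \eqref{exact} if we set
\[H:=\frac{2H_1+(p+1)H_2}{p+3}.\]
By \eqref{sharp}, \eqref{omega} and the Cauchy--Schwarz inequality,
\[\frac{\bar e}{(1-2\delta)^4}\ge\frac{|A|^2+H_1^2}{12}+\frac{p+1}{24}H_2^2\ge\frac{|A|^2}{12}+\frac{p+3}{24}H^2,\]
which gives \eqref{d3}.

It remains to prove \eqref{d4}. After rescaling, $\zeta$ becomes $\eps$-Lipschitz. On $S$, \eqref{defk} gives $|a\rho\ell-1|\le e+\sqrt e$ and $a\rho\ell^2\le2+2e$. Therefore
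\[|\zeta(z-\tau v)\,a\rho\ell-\zeta(z)|\le\eps(2+2e)+e+\sqrt e\le C(\eps+e/\eps),\]
while $|\zeta(z)|\le e$ outside $S$. We integrate, using \eqref{area} and \eqref{exact}, and multiply by $\eps^n$.
\end{proof}

\section{Compactness and lower bound}\label{sec:limit}

Consider a sequence as in Theorem \ref{main}. We have $|E_j|\le C\eps_j$ and $W_p^p(\one_{E_j},g_j)\le C\eps_j^{p+1}$, so H\"older's inequality gives $\eps_j^{-1}W_1(\one_{E_j},g_j)\le C\eps_j$. Hence $\eps_j^{-1}g_j\to\mu$.

We pass to a subsequence along which the lower limit of the energies is a limit, denoted by $\cE_\infty$; further subsequences will not be relabelled. We apply Lemma \ref{smoothing} with $\eta=\eps_j^2$, and still call $E_j$ the resulting smooth sets. Fix $\delta\in(0,1/4)$ and let $\Sigma_j$, $\nu_j$, $\sigma_j$, $\Theta_j$, $A_j$, $H_j$ be as in Proposition \ref{director}. The perimeters are bounded by \eqref{energy}, so $\sigma_j\to\mu$ weakly* by \eqref{d4}. Setting
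\[f_j:=\eps_j^{-1}|\Theta_j-\nu_j|+|D_{\Sigma_j}\Theta_j|,\]
we have, for some $\Lambda\ge1$,
\begin{equation}\label{bounds}
\int(1+f_j^2)\d\sigma_j\le\Lambda,\qquad\Lip\Theta_j\le\Lambda/\eps_j,\qquad|E_j|\to0.
\end{equation}
From now on constants may also depend on $\Lambda$. We omit the index $j$ when it is fixed.

\subsection{Density bounds and rectifiability}

We have no bound on the curvature of $\Sigma$. As in \cite{LR}, the derivative of the director serves as a substitute.

\begin{lemma}\label{ibp}
For every Lipschitz function $\psi$ on $\Sigma$,
\begin{equation}\label{ibp1}
\Big|\int\big[\nabla_\Sigma\psi+\psi\,(D_\Sigma\Theta)^T\nu-\psi\,(\dive_\Sigma\Theta)\nu\big]\d\sigma\Big|\le2\int|\Theta-\nu|\,|\nabla_\Sigma\psi|\d\sigma.
\end{equation}
In particular, for every $C^1$ vector field $X$,
\begin{equation}\label{firstvar}
\Big|\int\dive_\Sigma X\d\sigma\Big|\le C\int\big(|X|+\eps|DX|\big)f\d\sigma.
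\end{equation}
\end{lemma}

\begin{proof}
The divergence theorem in $E$ gives $\int(\nu_i\partial_ku-\nu_k\partial_iu)\d\sigma=0$ for smooth $u$. Only tangential derivatives are involved, so this extends to Lipschitz functions on $\Sigma$. Taking $u=\psi\Theta_i$ and summing over the components $i$, we see that the integral on the left of \eqref{ibp1} equals
\[\int\big[(1-\nu\cdot\Theta)\nabla_\Sigma\psi+\big((\Theta-\nu)\cdot\nabla_\Sigma\psi\big)\nu\big]\d\sigma.\]
This proves \eqref{ibp1}. Applying it to the components of $X$ gives \eqref{firstvar}.
\end{proof}

The next lemma combines De Giorgi's density argument for reduced boundaries (Chapter 15 of \cite{Mag}) below the scale $\eps$ with a monotonicity formula above it. A similar separation of scales is used for phase fields in \cite{RS}.

\begin{lemma}\label{density}
For $1\le L\le1/(4\eps)$ there is a Borel set $Z^L\subset\Sigma$ such that $\sigma(\Sigma\setminus Z^L)\le C/L$ and
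\[\sigma(B_r(z))\ge r^n/C\qquad\text{for all }z\in Z^L\text{ and }0<r\le1/L.\]
\end{lemma}

\begin{proof}
Let $Z^L$ be the set of $z\in\Sigma$ such that
\begin{equation}\label{maximal}
\int_{B_r(z)}f\d\sigma\le L\,\sigma(B_r(z))\qquad\text{for all }r>0.
\end{equation}
The bound on its complement follows from \eqref{bounds} and the Besicovitch covering theorem. Assume, after a translation, that $0\in Z^L$, and put $r_0:=\eps/(4\Lambda)$.

For $r\le r_0$ we have $\int_{B_r}|\nu-\Theta(0)|\d\sigma\le(L\eps+\frac14)\sigma(B_r)\le\frac12\sigma(B_r)$. Since $\Theta(0)\cdot\nu\ge1-|\nu-\Theta(0)|$, it follows that $|\int_{B_r}\nu\d\sigma|\ge\frac12\sigma(B_r)$. Let $u(r):=|E\cap B_r|>0$. For a.e. $r$ the divergence theorem gives $|\int_{B_r}\nu\d\sigma|\le u'(r)$, so that $\Per(E\cap B_r)\le3u'(r)$. The isoperimetric inequality yields $u^{n/d}\le Cu'$, and thus $u(r)\ge r^d/C$. The same holds for $|B_r\setminus E|$. By the relative isoperimetric inequality, $\sigma(B_r)\ge r^n/C$ for $r\le r_0$.

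For $r\ge r_0$, write $s:=|x|/r$ and set
\[\chi(s):=(1-s)_+^2,\qquad I(r):=\int\chi(s)\d\sigma,\qquad X(x):=\chi(s)\,x.\]
Then $rI'=\int s|\chi'|\d\sigma$, $\dive_\Sigma X\ge n\chi-s|\chi'|$ and $|DX|\le C(\chi+s|\chi'|)$. Both $\chi$ and $\chi+s|\chi'|=(1-s^2)_+$ are nonincreasing. Hence \eqref{firstvar}, \eqref{maximal} and the layer cake formula give
\[nI-rI'\le CLr\,I+CL\eps\,(I+rI'),\]
and therefore
\[\frac{\mathrm d}{\mathrm dr}\log\frac{I(r)}{r^n}\ge-CL-\frac{CL\eps}r.\]
The integral of the right-hand side over $[r_0,1/L]$ is at least $-C-CL\eps\log(4\Lambda/(L\eps))$, which is bounded from below because $L\eps\le1/4$. We conclude since $\sigma(B_r)\ge I(r)$ and $I(r_0)\ge\frac14\sigma(B_{r_0/2})\ge r_0^n/C$.
\end{proof}

Let $V_j$ be the image of $\sigma_j$ under $x\mapsto(x,\nu_j(x))$. We may assume that $V_j\to V$ weakly* on $\R^d\times\mathbb S^n$; the first marginal of $V$ is $\mu$.

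\begin{proposition}\label{rect}
We have $\mu=\vartheta\cH^n\res\Gamma$ for a countably $n$-rectifiable set $\Gamma$ and a positive function $\vartheta$. If $\nu$ is a unit normal to $\Gamma$, then $\xi=\pm\nu(x)$ for $V$-a.e. $(x,\xi)$.
\end{proposition}

\begin{proof}
Fix $L$ and let $\mu^L$ be a weak* limit point of $\sigma_j\res Z_j^L$. Then $\mu-\mu^L$ is nonnegative with mass at most $C/L$. Along the corresponding subsequence every $x\in\spt\mu^L$ is a limit of points of $Z_j^L$, so $\mu(\overline B_{2r}(x))\ge r^n/C$ for $r\le1/L$. As $L$ is arbitrary, $\mu$ has positive lower $n$-density $\mu$-a.e. By \eqref{firstvar} and \eqref{bounds},
\[\Big|\int\tr(P_\xi DX)\d V\Big|\le C\|X\|_\infty\qquad\text{for all }X\in C_c^1(\R^d;\R^d).\]
Allard's rectifiability theorem \cite[5.5]{All72} states that a varifold with locally bounded first variation, whose weight has positive upper density almost everywhere, is rectifiable. We apply it to the image of $V$ under $(x,\xi)\mapsto(x,\xi^\perp)$.
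\end{proof}

\subsection{Multiplicities are even}

The compactness theorem for integral varifolds cannot be used, because \eqref{firstvar} does not bound the first variation of $\Sigma_j$ as a measure. We use instead the argument behind Allard's strong constancy lemma \cite{All86}, see also \cite{DDG}.

\begin{proposition}\label{even}
The multiplicity $\vartheta$ is an even integer $\mu$-a.e.
\end{proposition}

\begin{proof}
We may assume that $f_j\sigma_j$ converges weakly* to a measure $\lambda$. For $\mu$-a.e. $x_0$ the blow-ups of $\mu$ at $x_0$ converge to $\vartheta(x_0)\cH^n\res\nu(x_0)^\perp$, the point $x_0$ is a Lebesgue point of $\nu\otimes\nu$, and $\lambda(\overline B_r(x_0))=O(r^n)$. Fix such a point and put $\vartheta_0:=\vartheta(x_0)$. We use coordinates $(y,t)\in\R^n\times\R$ in which $x_0=0$ and the tangent plane is $\{t=0\}$, and we write $U_r$ for the centered ball of radius $r$ in $\R^n$.

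Take $r_i\to0$ and set $\hat E_i:=E_{j_i}/r_i$, with boundary $\hat\Sigma_i$, surface measure $\hat\sigma_i$ and normal $(\hat\nu_y,\hat\nu_t)$. If $j_i\to\infty$ fast enough, then by Proposition \ref{rect}
\[\hat\sigma_i\to\vartheta_0\cH^n\res\{t=0\},\qquad\int_{B_3}|\hat\nu_y|\d\hat\sigma_i\to0,\qquad|\hat E_i|\to0,\]
and $r_i^{-n}\int_{B_{3r_i}}f_{j_i}\d\sigma_{j_i}$ stays bounded. By \eqref{firstvar}, for $X\in C_c^1(B_3;\R^d)$,
\begin{equation}\label{blow}
\Big|\int\dive_{\hat\Sigma_i}X\d\hat\sigma_i\Big|\le C(x_0)\big(r_i\|X\|_\infty+\eps_{j_i}\|DX\|_\infty\big).
\end{equation}

Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and define
\[N_i(y):=\sum_{t\,:\,(y,t)\in\hat\Sigma_i}\chi(t),\qquad y\in U_2.\]
By the area formula $\int N_i\zeta\d y=\int\zeta\chi|\hat\nu_t|\d\hat\sigma_i$, so $N_i\to\vartheta_0$ as distributions in $U_2$. For $\zeta\in C_c^\infty(U_2)$ and a horizontal unit vector $u$, the tangential divergence of $X=\zeta(y)\chi(t)u$ differs from $\chi|\hat\nu_t|\partial_u\zeta$ by at most $C|\hat\nu_y|\,\|\nabla\zeta\|_\infty$. Thus \eqref{blow} gives $|\int N_i\nabla\zeta\d y|\le o(1)\|\nabla\zeta\|_\infty$, uniformly in $\zeta$. In particular
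\[\Big|\int N_i\,\Delta\zeta\d y\Big|\le o(1)\|D^2\zeta\|_\infty.\]
By the Hahn--Banach theorem, $\Delta N_i=\dive\dive Y_i$ in $U_2$, for matrix-valued measures $Y_i$ whose total variations tend to $0$.

Extend $N_i$ and $Y_i$ by zero and mollify them into $\tilde N_i$ and $\tilde Y_i$, at a scale less than $1$ and so small that $\|\tilde N_i-N_i\|_{L^1}\to0$. Let $w_i:=\Delta^{-1}\dive\dive\tilde Y_i$, a sum of second order Riesz transforms. By the weak $L^1$ estimate of Calder\'on and Zygmund, $w_i\to0$ in measure. Also $w_i\to0$ as distributions, since $D^2\Delta^{-1}\zeta$ is bounded for every test function $\zeta$. The functions $\tilde N_i-w_i$ are harmonic in $U_1$ and converge to $\vartheta_0$ as distributions, hence pointwise by the mean value property. It follows that $N_i\to\vartheta_0$ in measure in $U_1$.

Finally, for all $y\in U_1$ outside a set of vanishing measure, the vertical line through $y$ is transversal to $\hat\Sigma_i$ (by Sard's theorem), does not meet $\hat\Sigma_i$ for $1\le|t|\le2$, and meets $\hat E_i$ in a set of length less than $1$. The points $(y,\pm1)$ then lie outside the closure of $\hat E_i$, so $N_i(y)$ is an even integer. Therefore $\vartheta_0$ is an even integer too.
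\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to find $A$ and to bound it. We regard $A_j$ and $H_j$ as functions of $(x,\xi)$; they are bounded in $L^2(V_j)$ by \eqref{d3}. By weak compactness and lower semicontinuity for such pairs of measures and functions \cite[Theorem 4.4.2]{Hut}, we may assume that $A_jV_j\to\tilde AV$ and $H_jV_j\to\tilde HV$, where on every open set the $L^2$ norms of $\tilde A$ and $\tilde H$ are at most the lower limits of those of $A_j$ and $H_j$. The matrix $\tilde A$ is symmetric. By \eqref{d2} we have $\tilde H=\tr\tilde A$, and also
\[\int|A_j\nu_j|\d\sigma_j=\int|(A_j-D_{\Sigma_j}\Theta_j)\nu_j|\d\sigma_j\to0,\]
so that $\tilde A\xi=0$.

Let $\varphi\in C_c^1(\R^d\times\R^d)$ and apply \eqref{ibp1} to $\psi=\varphi(x,\Theta_j(x))$, for which
\[\nabla_{\Sigma_j}\psi=P_{\nu_j}\nabla_x\varphi+(D_{\Sigma_j}\Theta_j)^T\nabla_\xi\varphi.\]
The right-hand side of \eqref{ibp1} is $O(\eps_j)$ by \eqref{bounds}. On the left we may replace $D_{\Sigma_j}\Theta_j$ by $A_j$, thanks to \eqref{d2}. We may then replace $\Theta_j$ by $\nu_j$ in the arguments of $\varphi$ and $\nabla\varphi$, since by uniform continuity this changes these functions by $o(1)$ in $L^2(\sigma_j)$. In the limit,
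\[\int\big[P_\xi\nabla_x\varphi+\tilde A\nabla_\xi\varphi-\varphi\,(\tr\tilde A)\,\xi\big]\d V=0.\]
Disintegrate $V=\mu\otimes V_x$, where $V_x$ is a probability on $\{\pm\nu(x)\}$, and set
\[A(x):=\int\big(\xi\cdot\nu(x)\big)\tilde A(x,\xi)\d V_x(\xi).\]
If $\varphi$ is even in $\xi$, then $\nabla_\xi\varphi$ and $\varphi\,\xi$ are odd, and the last identity becomes \eqref{curv}. With Propositions \ref{rect} and \ref{even}, this shows that $\mu$ is a membrane.

Since $Q_p$ is even and convex, Jensen's inequality gives, for every open set $U\subset\R^d$,
\begin{equation}\label{local}
\int_UQ_p(A)\d\mu\le\int_{U\times\mathbb S^n}Q_p(\tilde A)\d V\le\liminf_{j\to\infty}\int_U\Big(\frac{p+3}{24}H_j^2+\frac{|A_j|^2}{12}\Big)\d\sigma_j.
\end{equation}
By \eqref{d3}, $\int Q_p(A)\d\mu\le(1-2\delta)^{-4}\cE_\infty$. The left-hand side depends only on $\mu$, so we may let $\delta\to0$.\qed

\section{Large minimizers are round vesicles}\label{sec:vesicle}

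We now take $d=3$ and consider
\[J(m):=\inf\Big\{\Per(E)+\frac1pW_p^p(\one_E,g):\ (E,g)\text{ admissible},\ |E|=m\Big\}.\]
Set $\beta_p:=\frac{4\pi}3(p+4)$. The limit problem is solved by the Li--Yau inequality, in the form given by Simon \cite{Sim}. Its equality case is also known, see \cite{LS}, and we recall the argument.

\begin{lemma}\label{sphere}
Every nonzero membrane in $\R^3$ satisfies $\int Q_p(A)\d\mu\ge\beta_p$. Equality holds if and only if $\mu$ is twice the surface measure of a round sphere.
\end{lemma}

\begin{proof}
Let $H:=\tr A$. Since $|A|^2\ge H^2/2$, we have $Q_p(A)\ge\frac{p+4}{24}H^2$. By \eqref{curv}, $\mu$ is the weight of an integral varifold of finite mass with mean curvature vector $-H\nu\in L^2(\mu)$. For such a varifold Simon's monotonicity identity (see \cite{Sim} and Appendix A of \cite{KS}), with radii tending to $0$ and to $\infty$, reads
\[\pi\vartheta(x_0)+\int\Big(\frac{H(x)}4-\frac{(x-x_0)\cdot\nu(x)}{|x-x_0|^2}\Big)^2\d\mu(x)=\frac1{16}\int H^2\d\mu\]
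for $\mu$-a.e. $x_0$. As $\vartheta\ge2$, we get $\int H^2\d\mu\ge32\pi$, and the inequality follows. Doubly covered spheres give equality.

Conversely, equality forces $\int H^2\d\mu=32\pi$, $\vartheta=2$ a.e., and
\[H(x)|x-x_0|^2=4(x-x_0)\cdot\nu(x)\qquad\text{for }\mu\otimes\mu\text{-a.e. }(x,x_0).\]
Fixing a suitable $x$ with $H(x)\ne0$, we see that $\mu$-a.e. $x_0$ lies on one sphere, of radius $R$ say. Then $\nu$ is a.e. normal to this sphere, and the same relation gives $|H|=2/R$ a.e. Hence $\mu(\R^3)=8\pi R^2$, so the whole sphere is covered twice.
\end{proof}

\begin{theorem}\label{vesicle}
Let $d=3$ and $p\ge1$. As $m\to\infty$,
\[J(m)=\frac{p+1}p\,m+\frac{4\pi}3(p+4)+o(1).\]
Moreover, let $(E_j,g_j)$ be admissible pairs with $m_j:=|E_j|\to\infty$ and
\[\Per(E_j)+\frac1pW_p^p(\one_{E_j},g_j)=J(m_j)+o(1).\]
Then, up to translations, the uniform probability on $\sqrt{8\pi/m_j}\,E_j$ converges narrowly to the uniform probability on the unit sphere.
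\end{theorem}

\begin{proof}
If $|E|=m$ and $\eps:=\sqrt{8\pi/m}$, then $|\eps E|=8\pi\eps$, and \eqref{scaling} with $n=2$ gives
\[\cG_{\eps,p}\big(\eps E,g(\cdot/\eps)\big)=\Per(E)+\frac1pW_p^p(\one_E,g)-\frac{p+1}p\,m.\]
Proposition \ref{recovery}, applied to the unit sphere, therefore gives the upper bound on $J$. It suffices to prove the following claim: if $\eps_j\to0$, $|E_j|=8\pi\eps_j$ and $\cG_{\eps_j,p}(E_j,g_j)\to\cE_\infty\le\beta_p$, then $\cE_\infty=\beta_p$, and a subsequence of translates of $\eps_j^{-1}\one_{E_j}$ converges narrowly to $2\cH^2\res\mathbb S^2$.

We regularize the sets as in Section \ref{sec:limit}, with $\delta=1/20$. By \eqref{d4}, $\sigma_j(\R^3)\to8\pi$. For a fixed large $L$ and all large $j$, the sets $Z_j^L$ of Lemma \ref{density} are nonempty, and we translate so that $0\in Z_j^L$. Along a subsequence $\sigma_j$ then converges weakly* to a nonzero measure $\mu$. Theorem \ref{main} and Lemma \ref{sphere} show that $\cE_\infty=\beta_p$ and that $\mu$ is a doubly covered sphere.

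Suppose that $\mu(\R^3)<8\pi$. Choose $R_j\to\infty$ so slowly that $\sigma_j(B_{R_j})\to\mu(\R^3)$. For a fixed large $L'$ and all large $j$, Lemma \ref{density} provides points $z_j\in Z_j^{L'}\setminus B_{R_j}$. Along a further subsequence, the translates of $\sigma_j$ by $-z_j$ converge to a second nonzero membrane. For fixed $R$ the balls $B_R$ and $B_R(z_j)$ are eventually disjoint. We apply \eqref{local} to both limits with $U=B_R$, add the two inequalities and let $R\to\infty$. By \eqref{d3} and Lemma \ref{sphere},
\[2\beta_p\le(1-2\delta)^{-4}\cE_\infty=(10/9)^4\beta_p,\]
which is false. Hence $\mu(\R^3)=8\pi$. The sphere thus has radius $1$ and no mass is lost, so the convergence is narrow.
\end{proof}

\end{document}
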